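\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\db}{\bar\partial}
\newcommand{\oX}{\overline X}
\newcommand{\oE}{\overline E}
\newcommand{\Ec}{E^{\mathrm{can}}}
\newcommand{\sN}{\mathsf N}
\newcommand{\sK}{\mathsf K}
\newcommand{\sB}{\mathsf B}
\newcommand{\sd}{\mathsf d}
\newcommand{\sk}{\mathsf k}
\newcommand{\pr}{\mathsf p}
\newcommand{\cX}{\overline{\mathcal X}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cO}{\mathcal O}
\newcommand{\adeg}{\widehat{\deg}}
\newcommand{\aTd}{\widehat{\mathrm{Td}}}
\newcommand{\ach}{\widehat{\mathrm{ch}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\rk}{rk}
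\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator*{\LIM}{LIM}

\newtheorem{thm}{Theorem}[section]
\newtheorem{Lem}[thm]{Lemma}
\newtheorem{Prop}[thm]{Proposition}
\newtheorem{Assump}[thm]{Assumption}
\newtheorem{Rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Analytic torsion for complex hyperbolic cusps]
{Analytic torsion for complex hyperbolic cusps\\
and the arithmetic Riemann--Roch theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We define a renormalized Quillen metric on complete Hermitian manifolds with
complex hyperbolic cusps, in any dimension $n\ge2$, and prove a gluing formula
comparing it with the Quillen metric of the compactification. As an application
we obtain an arithmetic Riemann--Roch theorem for automorphic vector bundles on
non-compact ball quotients, in particular on Picard modular varieties. The
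contribution of the cusps is explicit up to two constants, which depend only on
the type of the bundle.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction: basics on holomorphic analytic torsion}

\subsection{Ray--Singer holomorphic torsion}

Let $(\oX,\omega)$ be a compact Hermitian manifold of complex dimension $n$, and
$(\oE,h)$ a Hermitian holomorphic vector bundle. We normalize as in \cite{GS}:
the forms $dz_\alpha$ are orthonormal for
$\omega=\frac{i}{2\pi}\sum dz_\alpha\wedge d\bar z_\alpha$, and the volume form
is $\omega^n/n!$. Put $\eth=\db+\db^*$, and let $\Delta_q$ be the restriction of
$\Delta=\eth^2$ to $(0,q)$-forms with values in $\oE$. In terms of the zeta
functions $\zeta_q$ of the $\Delta_q$, the logarithmic analytic torsion of Ray
and Singer \cite{RS} is
\[
\theta:=-\sum_q(-1)^q\,q\,\zeta_q'(0).
\]
Write $\sN$ for the degree operator, $\Pi$ for the harmonic projection, $\gamma$
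for Euler's constant, and $\LIM$ for the constant term of an asymptotic
expansion. The Mellin transform gives
\begin{equation}\label{G}
\theta=-\LIM_{t\to0}G(e^{-\gamma}t),\qquad
G(t):=\int_t^\infty\Bigl(\Str(\sN e^{-t'\Delta})-\Str(\sN\Pi)\Bigr)\frac{dt'}{t'}.
\end{equation}

\subsection{Analytic torsion as a norm}

The \emph{Quillen metric} on the line
$\lambda(\oE)=\bigotimes_q(\det H^q(\oX,\oE))^{(-1)^q}$ is
\begin{equation}\label{Q}
\|\cdot\|_Q^2:=e^{\theta}\,\|\cdot\|^2_{L^2}.
\end{equation}
Let the metrics depend on a parameter $\sigma$, and let the bundle endomorphism
$U$ be the logarithmic derivative of the $L^2$ inner product. Then \cite{RS,BGS}
\begin{equation}\label{var}
\partial_\sigma\Str(\sN e^{-t\Delta})=t\partial_t\Str(Ue^{-t\Delta}),\qquad
\partial_\sigma\log\|\cdot\|_Q^2=\LIM_{t\to0}\Str(Ue^{-t\Delta}).
\end{equation}
The last expression is the integral of a local density, whether or not $\omega$
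is K\"ahler.

\subsection{The arithmetic Riemann--Roch theorem}

The Cheeger--M\"uller theorem computes the torsion of the de Rham complex from
combinatorial data. Its counterpart for the Dolbeault complex computes the
Quillen metric from arithmetic intersection numbers. It is due to Gillet and
Soul\'e and rests on the work of Bismut and Lebeau \cite{BL}.

\begin{thm}[\cite{GS}]\label{GSthm}
Let $\cX$ be smooth and projective over $\Z[1/M]$, with tangent bundle $\cT$, and
let $\overline\cE$ be a vector bundle on $\cX$. Choose a smooth K\"ahler metric
and a smooth Hermitian metric over $\oX=\cX(\C)$, invariant under complex
conjugation. Then in $\R/\sum_{p|M}\mathbb Q\log p$
\[
\adeg\,\lambda(\overline\cE)_Q=\adeg\bigl(\aTd(\cT)\,\ach(\overline\cE)\bigr)
-\frac12\int_{\oX}\Td(T\oX)\,R(T\oX)\,\ch(\oE).
\]
Here $R$ is the additive class given by
$\sum_{l\ \mathrm{odd}}\bigl(2\zeta'(-l)+\zeta(-l)(1+\dots+\frac1l)\bigr)x^l/l!$.
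\end{thm}

\subsection{Riemann--Roch type theorems in non-compact settings}

Many Shimura varieties are non-compact. Their invariant metrics are singular on
a toroidal compactification and their Laplacians have continuous spectrum, so
Theorem \ref{GSthm} does not apply to them. Extending it is a long-standing
problem.

For curves with cusps the problem is solved. Takhtajan and Zograf \cite{TZ}
found the curvature formula. The arithmetic theorem is due to Freixas i Montplet
\cite{Fre}, and to Freixas i Montplet and von Pippich \cite{FP} in the presence
of elliptic points. Finski \cite{Fin} compared the Quillen metrics of cusp
metrics and of smooth metrics.

In higher dimensions, Burgos Gil, Kramer and K\"uhn \cite{BKK} defined the
arithmetic characteristic numbers of automorphic bundles, building on Mumford
\cite{Mum}. Berman and Freixas i Montplet \cite{BF} proved a Hilbert--Samuel
theorem, which gives the leading term for large weight. Bruinier and Howard
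\cite{BH} computed arithmetic volumes of unitary Shimura varieties. We know of
no earlier extension of Theorem \ref{GSthm} itself to non-compact locally
symmetric varieties of dimension at least two. We prove one here for ball
quotients.

\subsection{Gluing formula and reduction to the model case}

For the de Rham complex, gluing formulas such as that of Lesch \cite{Les} reduce
questions on non-compact spaces to a model end. Vertman \cite{Ver} used this for
real cusps. Lye and Vertman \cite{LV} used it for fibred boundary metrics, where
they renormalize the torsion, prove a gluing formula, and compare with compact
spaces.

We follow the same three steps for the Dolbeault complex, on a different class
of ends. These gluing formulas come from exact sequences for a cut along a real
hypersurface, and they do not carry over. We prove instead that the effect of
closing off a cusp does not depend on the rest of the manifold. For curves this
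is close to the compact perturbation theorem of \cite{Fin}. In higher dimensions
a cusp has moduli, and a second argument, based on its scaling symmetry,
determines how they enter.

\section{Statement of the main results}

\subsection{Manifolds with complex hyperbolic cusps}

Fix $n\ge2$ and put $g=n-1$. Let $A=\C^g/\Lambda$ be an abelian variety with a
Hermitian line bundle $\pi\colon L\to A$ such that
\[
\omega_A:=-c_1(L)=\frac{i}{2\pi}\sum dy_\alpha\wedge d\bar y_\alpha .
\]
We write $\sd=\int_A\omega_A^g/g!=\dim H^0(A,L^{-1})$, and $u(v)=-\log|v|^2$ for
$v\in L$. Thus $u=\infty$ on the zero section. If $n=2$ and
$A\cong\C/(\Z+\tau\Z)$, we set, with Dedekind's function $\eta$,
\[
\sk(A,L):=\log\bigl(\sd\cdot\operatorname{Im}\tau\,|\eta(\tau)|^4\bigr).
\]
If $n\geq3$ we set $\sk(A,L):=0$.

A \emph{type} is a finite-dimensional unitary representation
$V=\bigoplus_{m\in\Z}V_m$ of $U(g)$, graded orthogonally by subrepresentations,
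together with a $U(g)$-invariant form
$\vartheta=\sum d\bar y_\alpha\otimes\vartheta_\alpha$, where the
$\vartheta_\alpha$ commute and map $V_m$ to $V_{m-1}$. The integers $m$ with
$V_m\ne0$ are its \emph{weights}. A type defines the holomorphic bundle
$\cV=(A\times V,\db+\vartheta)$ on $A$.

A \emph{profile} $\pr=(a,b,w_m)$ is a collection of positive smooth functions of
$u$. It defines metrics on $L\setminus A$ and on $\pi^*\cV$ by
\[
a\,\pi^*\omega_A+b\,\frac{i}{2\pi}\,\partial u\wedge\db u,\qquad
\bigoplus_m w_m\,|\cdot|^2_{V_m}.
\]
The first is K\"ahler if $b=-a'$. The \emph{cusp profile} is $a=u^{-1}$,
$b=u^{-2}$, $w_m=u^m$. It gives the complex hyperbolic metric
$-\frac i{2\pi}\partial\db\log u$.

\begin{Assump}\label{A}
Let $\oX$ be a compact complex manifold of dimension $n$, $D=\bigsqcup_iA_i$ a
smooth divisor, and $\Ec$ a holomorphic vector bundle on $\oX$. Let $\omega$ and
$h$ be Hermitian metrics on $X=\oX\setminus D$ and on $E=\Ec|_X$.
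\begin{enumerate}
\item A neighbourhood of each $A_i$ is identified with $\{u>u_0\}\subset L_i$,
for a line bundle $L_i\to A_i$ as above. There $\Ec=\pi^*\cV$ for a fixed type
$V$, and $\omega,h$ are given by the cusp profile.
\item Either all weights of $V$ are $\le0$, in which case we put
$\varepsilon=1$ and $\oE=\Ec$, or all weights are $\ge n+1$, in which case we put
$\varepsilon=-1$ and $\oE=\Ec(-D)$.
\end{enumerate}
\end{Assump}

The main examples are the quotients $X=\Gamma\backslash\mathbb B^n$ of the ball
by torsion-free non-uniform lattices $\Gamma\subset SU(n,1)$ whose parabolic
elements are unipotent. Here $\oX$ is the toroidal compactification \cite{Mok},
$E$ is an automorphic bundle, and $\Ec$ is Mumford's canonical extension. The
line bundle $\mathcal L$ of modular forms, with $\mathcal L^{n+1}=K_X$, has
weight $1$. The bundle $\Omega^1_X$ has the frame $dy_\alpha,\partial u$, with
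weights $1$ and $2$. Every irreducible automorphic bundle is a summand of a
tensor product of these bundles and their duals, so (1) holds. Condition (2)
holds for $\cO_X$, for $TX$, for $\mathcal L^k$ with $k\le0$ or $k\ge n+1$, and
for $E\otimes\mathcal L^k$ with any automorphic $E$ and all but finitely many
$k$.

\subsection{First main result: the renormalized Quillen metric}

\begin{thm}\label{main1}
Impose Assumption \ref{A}.
\begin{enumerate}
\item Zero is not in the essential spectrum of $\Delta$. The inclusion of smooth
forms on $\oX$ induces an isomorphism $H^q(\oX,\oE)\cong\ker_{L^2}\Delta_q$.
\item The renormalized heat traces
\[
\Tr^Re^{-t\Delta_q}:=\LIM_{Y\to\infty}\int_{X\setminus\{u\ge Y\}}
\tr e^{-t\Delta_q}(x,x)
\]
exist, and their zeta functions are regular at zero. Hence \eqref{G} and
\eqref{Q} define a renormalized Quillen metric $\|\cdot\|_Q$ on $\lambda(\oE)$.
\end{enumerate}
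\end{thm}

\subsection{Second main result: gluing formula and comparison with $\oX$}

A \emph{cap at height $T$} is a profile which equals the cusp profile for
$u\le T$, and for which $a$, $e^ub$ and $w_m$ are smooth positive functions of
$e^{-u}$ near $e^{-u}=0$. If $\varepsilon=-1$, we require this of $e^{-u}w_m$
instead of $w_m$. Inserting a cap $\pr$ at a height $T>u_0$ into all cusps gives
smooth metrics on $\oX$ and $\oE$, and thus an ordinary Quillen metric
$\|\cdot\|_{Q,\pr}$. There are K\"ahler caps at every height.

\begin{thm}\label{main2}
There are constants $c(V,\pr)$ and $e(V)$, depending only on $n$ and the
indicated data, such that under Assumption \ref{A}
\begin{equation}\label{comparison}
\log\frac{\|\cdot\|_Q^2}{\|\cdot\|^2_{Q,\pr}}
=\sum_i\Bigl(c(V,\pr)\,\sd_i+e(V)+\frac{\varepsilon\rk V}{2}\,\sk(A_i,L_i)\Bigr).
\end{equation}
\end{thm}

Thus for $n\ge3$ only the number of cusps and their degrees enter. For $n=2$ the
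moduli of the cusps enter through Dedekind's function.

\subsection{Third main result: the arithmetic Riemann--Roch theorem}

Let $\cX$ be smooth and projective over $\Z[1/M]$, let $\cD\subset\cX$ be a
smooth relative divisor with normal bundle $\mathcal N$, and let $\cE$ be a
vector bundle on $\cX$. Suppose that $\cX(\C)$ is a disjoint union of
compactified ball quotients with boundary $\cD(\C)=\bigsqcup A_i$. Suppose that
$\cE_\C$ is the canonical extension of an automorphic bundle satisfying
Assumption \ref{A}, with metrics invariant under conjugation. Picard modular
varieties of neat level have such models for suitable $M$.

Put $\overline\cE=\cE$ if $\varepsilon=1$, and $\overline\cE=\cE(-\cD)$ if
$\varepsilon=-1$. We give $\cT_{\log}=\cT(-\log\cD)$ and $\cE$ their singular
automorphic metrics, and take their arithmetic characteristic numbers in the
sense of \cite{BKK}. On $\cD$ we use $\omega_{A_i}$, the metric of
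$\mathcal N_\C=L_i$, and the constant metric of $V$. Let
\[
\mathsf b(x):=\frac12\coth\frac x2-\frac1x+\frac\varepsilon2\ \in\mathbb Q[[x]].
\]

\begin{thm}\label{main3}
There is a constant $C(V)$, depending only on $n$ and $V$, such that the
renormalized Quillen metric satisfies, in $\R/\sum_{p|M}\mathbb Q\log p$,
\begin{align*}
\adeg\,\lambda(\overline\cE)_Q
={}&\adeg\bigl(\aTd(\cT_{\log})\,\ach(\cE)\bigr)
-\frac12\int_{\oX}\Td(T_{\log})\,R(T_{\log})\,\ch(\Ec)\\
&+\adeg_{\cD}\Bigl(\mathsf b\bigl(\widehat c_1(\mathcal N)\bigr)\,
\aTd(\cT_\cD)\,\ach(\cE|_\cD)\Bigr)\\
&+\sum_i\Bigl(C(V)\,\sd_i-\frac{e(V)}2-\frac{\varepsilon\rk V}{4}\,\sk(A_i,L_i)\Bigr).
\end{align*}
\end{thm}

For $E=\mathcal L^k$ with $k\ge n+1$, the space $H^0(\oX,\oE)$ consists of the
cusp forms of weight $k$, and its $L^2$ metric is the Petersson metric. The
theorem then relates the covolume of the lattice of integral cusp forms to the
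automorphic spectrum and to arithmetic intersection numbers.

\begin{Rem}
We do not evaluate $C(V)$ and $e(V)$ in closed form. They are the same for all
lattices $\Gamma$, and arise from explicit ordinary differential operators and
local integrals on the model of Section \ref{sec-model}. Bundles violating
Assumption \ref{A}(2), such as $\Omega^p_X$ for $0<p<n$, are not covered.
\end{Rem}

Until Section \ref{sec-proofs} we assume $\varepsilon=1$.

\section{$L^2$-cohomology and the spectral gap}

\subsection{Fourier decomposition}

A function on $L\setminus A$ on which the circle acts by its $j$-th character
has the form $v\mapsto e^{ju/2}\langle s(u),v^{\otimes j}\rangle$, with
$s(u)\in C^\infty(A,L^{-j})$. Accordingly the $j$-th Fourier mode of a form is
$\alpha+\db u\wedge\alpha'$, where $\alpha,\alpha'$ are functions of $u$ with
values in $\Omega^{0,*}(A,L^{-j}\otimes\cV)$. For any profile,
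\begin{equation}\label{modes}
\begin{split}
\db(\alpha+\db u\wedge\alpha')&=\db_A\alpha
+\db u\wedge\bigl((\partial_u+\tfrac j2)\alpha-\db_A\alpha'\bigr),\\
\|\alpha+\db u\wedge\alpha'\|^2&=\sum_{q,m}\int\rho_{q,m}
\bigl(b\,\|\alpha_{q,m}\|^2+\|\alpha'_{q,m}\|^2\bigr)\,du,
\qquad\rho_{q,m}=w_m\,a^{g-q}.
\end{split}
\end{equation}
Here $q$ is the degree on $A$, and $\db_A$ includes $\vartheta$. For the cusp
profile,
\[
\rho_{q,m}=u^{\beta+1},\qquad\beta:=q+m-n\le-1 .
\]
We enlarge $u_0$ so that $u_0\ge2|\beta|$ for all these $\beta$.

For $T\ge u_0+3$ put $\hat u=\min(u,T)$, and choose caps $\pr_T$ at height $T$
with
\[
a\asymp\hat u^{-1},\qquad w_m\asymp\hat u^{\,m},\qquad
b\asymp\hat u^{-2}e^{\hat u-u},
\]
uniformly in $T$. Let $\pr_\infty$ be the cusp profile. We write $L^2_T$ and
$\eth_T$ for the resulting spaces and operators. Smooth forms with compact
support in $X$ are a core for $\db$, $\db^*$ and $\eth_T$. For $T=\infty$ this
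follows from completeness. For $T<\infty$ it holds because $D$ has real
codimension two, so that these forms are dense in $H^1(\oX)$.

\subsection{A uniformly bounded homotopy}

Hardy's inequality is used below as in Zucker's $L^2$ Dolbeault lemma
\cite{Zuc}.

\begin{Lem}\label{K}
There is an operator $\sK$ of degree $-1$ on forms over $\{u>u_0\}$ which is
bounded on $L^2_T$, uniformly in $T\le\infty$, and satisfies
\[
\db\sK f+\sK\db f=f\qquad\text{for }f\in C_c^\infty(\{u_0<u<\infty\}).
\]
Consequently $\|f\|\le C\|\eth_Tf\|$ for all $f$ in the domain of $\eth_T$ with
support in $\{u\ge u_0+1\}$, where $C$ is independent of $T$.
\end{Lem}

\begin{proof}
On the $j$-th mode define
\[
\sK(\alpha+\db u\wedge\alpha')(u)=
\begin{cases}
\int_{u_0}^ue^{-j(u-v)/2}\alpha'(v)\,dv,&j\ge0,\\[2pt]
-\int_u^\infty e^{-j(u-v)/2}\alpha'(v)\,dv,&j<0.
\end{cases}
\]
These integral operators commute with $\db_A$, so the homotopy identity follows
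from \eqref{modes}. It remains to bound them from $L^2(\rho\,du)$ to
$L^2(\rho b\,du)$, where $\rho=\hat u^{\beta+1}$.

The function $b$ is bounded, $\rho$ is non-increasing, and
$\rho(u)\le e^{(v-u)/2}\rho(v)$ for $v\ge u\ge u_0$. Young's inequality therefore
gives a uniform bound for all $j\ne0$. For $j=0$ the weighted Hardy inequality
\cite{Muc} bounds the square of the norm by
\[
4\sup_x\int_x^\infty\rho b\,du\cdot\int_{u_0}^x\rho^{-1}du .
\]
For $x\le T$ the two factors are $O(x^\beta)$ and $O(x^{-\beta})$. For $x>T$ they
are $O(T^{\beta-1}e^{T-x})$ and $O(T^{-\beta}(1+x-T))$. So the supremum is
bounded uniformly in $T$.

Finally
$\|f\|^2=\langle\sK f,\db^*f\rangle+\langle\sK\db f,f\rangle\le C\|f\|\,\|\eth_Tf\|$
for compactly supported $f$, and this extends by density.
\end{proof}

\begin{Prop}\label{gap}
\begin{enumerate}
\item The inclusion of smooth forms on $\oX$ identifies $H^*(\oX,\oE)$ with the
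cohomology of the $L^2_T$ Dolbeault complex, for every $T\le\infty$.
\item There is $c_0>0$ such that, for all large $T\le\infty$, the spectrum of
$\eth_T$ meets $(-c_0,c_0)$ at most in $0$.
\item As $T\to\infty$, the $L^2_T$ metrics on $\lambda(\oE)$ converge to the
$L^2_\infty$ metric.
\end{enumerate}
\end{Prop}

\begin{proof}
(1) For $T<\infty$ this is the Dolbeault theorem. Let $\chi(u)$ vanish for
$u\le u_0+1$ and equal $1$ for $u\ge u_0+2$. Put
\[
\Phi:=1-\bigl(\db\,\chi\sK\chi+\chi\sK\chi\,\db\bigr)
=1-\chi^2-\db\chi\wedge\sK\chi+\chi\sK(\db\chi\wedge\,\cdot\,).
\]
All the norms agree on $\{u\le u_0+3\}$ and outside the cusps. The operators
$1-\chi^2$ and $\db\chi\wedge\sK\chi$ take values in forms supported there, and
the last term only depends on the restriction of its argument to that region.
Hence $\Phi$ is a chain map $L^2_T\to L^2_{T'}$, bounded uniformly in
$T,T'\le\infty$. On each $L^2_T$ it is homotopic to the identity, and so is
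$\Phi^2$. Thus $\Phi$ identifies all the cohomologies. A smooth form $f$ on $\oX$
lies in $L^2_\infty$ because $\beta<0$. If it is closed, then $\Phi f$ is
cohomologous to $f$ in every $L^2_T$. This proves (1).

(2) Let $T_l\to\infty$, where $T_l=\infty$ is allowed, and let $f_l$ be unit
vectors with $\eth_{T_l}f_l\to0$. Apply Lemma \ref{K} to $\chi_Yf_l$, where
$\chi_Y$ rises from $0$ to $1$ between $u=\sqrt Y$ and $u=Y$, with
$|d\chi_Y|\le C/\log Y$. We obtain
\begin{equation}\label{tails}
\limsup_l\|f_l\|_{L^2_{T_l}(u>Y)}\le C/\log Y .
\end{equation}
By elliptic regularity and Rellich's lemma, a subsequence converges locally in
$L^2$. By \eqref{tails} the limit is a unit vector in $\ker\eth_\infty$, and
inner products of such sequences pass to the limit.

Taking $T_l=\infty$ shows that $0$ is not in the essential spectrum of
$\eth_\infty$. By (1), $\dim\ker\eth_T$ is independent of $T\le\infty$. If
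non-zero eigenvalues of $\eth_{T_l}$ tended to zero, we would obtain too many
orthonormal vectors in $\ker\eth_\infty$.

(3) By the same argument, orthonormal bases of $\ker\eth_T$ subconverge to an
orthonormal basis of $\ker\eth_\infty$. By \eqref{tails} and the uniform bound on
$\Phi$, their images under $\Phi$ converge in $L^2_\infty$. So their cohomology
classes converge.
\end{proof}

\section{Asymptotics of the renormalized heat trace}

We write $\tr_q$ for the pointwise trace on $(0,q)$-forms, and measure distances
so that $e^{is\eth}$ has propagation speed one. If the Fourier transform $\hat F$
is supported in $[-\delta,\delta]$, then $\tr_qF(\eth)$ at a point depends only
on the $\delta$-ball around that point \cite{CGT}. Cutting off the Fourier
transform of the Gaussian gives
\begin{equation}\label{split}
e^{-t\lambda^2}=F_t(\lambda)+F'_t(\lambda),\qquad
\operatorname{supp}\hat F_t\subset[-\delta,\delta],
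\end{equation}
where $F_t'=O(t^\infty)$ in every Schwartz seminorm as $t\to0$.

\begin{Prop}\label{trace}
For every even Schwartz function $F$, as $Y\to\infty$,
\[
\int_{X\setminus\{u\ge Y\}}\tr_qF(\eth)=\nu_q(F)\log Y+\Tr_q^RF(\eth)+o(1),
\]
and $F\mapsto\Tr^R_qF(\eth)$ is continuous. As $t\to0$,
\[
\Tr^Re^{-t\Delta_q}\sim\sum_{l\ge-2n}a_l\,t^{l/2}+\sum_{l\ge0}a'_l\,t^{l-1/2}\log t .
\]
\end{Prop}

\begin{proof}
It suffices to treat one cusp. The first step is the familiar computation of the
unipotent terms in the trace formula, cf.\ \cite{BM,MP}.

\emph{Step 1: functions with small Fourier support.}
The manifold $\mathcal C=\{0<u<\infty\}\subset L$ with the cusp profile is
complete. It is the quotient of $\mathbb B^n=H\times(0,\infty)_u$ by a lattice
$\Gamma_\infty$ in the Heisenberg group $H=\C^g_y\times\R_s$. The centre of
$\Gamma_\infty$ is $\Z$, with quotient $\Lambda$, and the volume form is
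$u^{-n-1}du\,dy\,ds$. The groups $H$ and $U(g)$ and the dilations
$(y,s,u)\mapsto(\sqrt c\,y,cs,cu)$ act on $\mathbb B^n$ and on the bundle,
preserving all structures.

Let $\hat F$ be supported in $[-\delta,\delta]$, and let $F$ decay fast enough
for $F(\eth)$ to have a continuous kernel. On $\mathbb B^n$, let $\kappa(y,s)$ be
the trace in degree $q$ of this kernel between $(0,0,1)$ and $(y,s,1)$. It has
small support and depends on $y$ only through $|y|$. An element
$(\lambda,s_0)\in\Gamma_\infty$ contributes to $\tr_qF(\eth_{\mathcal C})$ at
$(y,s,u)$ the amount
\[
\kappa\bigl(\lambda/\sqrt u,\ (s_0\pm\omega_A(\lambda,y))/u\bigr).
\]
Fix $u_1>u_0$. For small $\delta$, the non-trivial elements do not contribute
where $u\le u_1$. Integrating the central ones over $u$ gives
$\sd\,\zeta(n)\int\kappa(0,s)|s|^{n-1}ds$.

For $\lambda\ne0$, the function $\omega_A(\lambda,\cdot)$ is equidistributed in
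$\R/\Z$. With $\bar\kappa(|y|)=\int\kappa(y,s)\,ds$, the non-central elements
therefore contribute
\[
\sd\sum_{\lambda\ne0}\int_0^Y\bar\kappa\Bigl(\frac{|\lambda|}{\sqrt u}\Bigr)\frac{du}{u^{n}}
=2\sd\int_0^\infty\bar\kappa(x)\,x^{2g-1}\sum_{0<|\lambda|<x\sqrt Y}|\lambda|^{-2g}\,dx .
\]
Counting lattice points shows that $\sum_{0<|\lambda|<x}|\lambda|^{-2g}$ equals
$\int_{1<|y|<x}|y|^{-2g}dy/\sd$, plus a constant, plus $O(1/x)$. Thus, with a
constant $\gamma_\Lambda$,
\begin{equation}\label{unip}
\begin{split}
\int_{u_1<u<Y}\tr_qF(\eth_{\mathcal C})={}&\kappa(0,0)\operatorname{vol}\{u>u_1\}
+\sd\,\zeta(n)\int\kappa(0,s)|s|^{n-1}ds\\
&+\int_H\kappa\cdot\bigl(\log Y+2\log|y|+\gamma_\Lambda\bigr)+o(1).
\end{split}
\end{equation}

\emph{Step 2: general functions.}
On $H$-invariant forms, $\eth_{\mathcal C}$ is a system with constant
coefficients in the variable $\log u$. For any $F$, these forms contribute a
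density $\nu_q(F)\,du/u$ to the trace. In the situation of Step 1, averaging over
$H$ shows that $\nu_q(F)=\int_H\kappa$.

Let $F_0$ be the convolution of $(1+\lambda^2)^{-n-1}$ with a non-negative,
non-zero, even Schwartz function of small Fourier support. By \eqref{unip}, the
orthogonal complement of the invariant forms contributes a finite amount to the
trace of $F_0(\eth_{\mathcal C})$ over $\{u>u_1\}$. Every Schwartz function
satisfies $|F|\le CF_0$, with $C$ bounded by a seminorm of $F$. This proves the
first statement on the end of $\mathcal C$. Lemma \ref{rel} transfers it to $X$.

\emph{Step 3: small times.}
By continuity, $F'_t$ in \eqref{split} contributes $O(t^\infty)$. For $F_t$ we
use the usual local expansion on the compact part of $X$, and \eqref{unip} on the
cusp. Insert the Gaussian parametrix for $\kappa$ and rescale $(y,s)$ by
$\sqrt t$. Each integral in \eqref{unip} then has an expansion in powers of
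$\sqrt t$, except that $2\log|y|$ also produces $\nu_q(F_t)\log t$. Up to
$O(t^\infty)$, the number $\nu_q(F_t)$ is a heat trace density in dimension one,
so its expansion contains only the powers $t^{l-1/2}$.
\end{proof}

By Proposition \ref{gap}(2) and the continuity of $\Tr^R_q$, the difference
$\Tr^Re^{-t\Delta_q}-\dim\ker\Delta_q$ decays exponentially as $t\to\infty$. The
expansion at $t=0$ contains no term $t^0\log t$. So the zeta functions are
regular at zero, and Theorem \ref{main1} is proved for $\varepsilon=1$.

\section{A gluing formula for the renormalized Quillen metric}

\begin{thm}\label{glue}
Let $(X,E)$ and $(X',E')$ satisfy Assumption \ref{A} with the same cusps
$(A_i,L_i)$ and the same type. Then for every cap $\pr$ that can be inserted in
both, the ratio $\|\cdot\|_Q/\|\cdot\|_{Q,\pr}$ is the same for $X$ and $X'$.
\end{thm}

\begin{proof}
Fix non-zero elements $\sigma\in\lambda(\oE)$ and $\sigma'\in\lambda(\oE')$. By
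\eqref{var}, a change of cap alters $\log\|\sigma\|^2_{Q,\pr}$ and
$\log\|\sigma'\|^2_{Q,\pr}$ by the same local integral over the cusps. So their
difference is independent of $\pr$. It suffices to show that for $\pr=\pr_T$ it
converges to $\log\|\sigma\|_Q^2-\log\|\sigma'\|_Q^2$ as $T\to\infty$. The $L^2$
norms converge by Proposition \ref{gap}(3), so we consider the torsions.

Fix a degree $q$. For an even Schwartz function $F$ put
\[
Z_T(F)=\Tr_qF(\eth_T)-\Tr_qF(\eth'_T),
\]
with renormalized traces if $T=\infty$. Identify the spaces $L^2_T$ by unitary
bundle maps which are the identity outside $\{u>T\}$. For compactly supported $f$
we then have $\eth_Tf=\eth_\infty f$ for large $T$. Hence $\eth_T\to\eth_\infty$
in the strong resolvent sense, and likewise on $X'$.

Split both traces according to $1=\chi^2+(1-\chi^2)$, with $\chi$ as in the proof
of Proposition \ref{gap}. Lemma \ref{rel} and finite propagation speed give:
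\begin{enumerate}
\item[(a)] $|Z_T(F)|$ is bounded by a Schwartz seminorm of $F$, uniformly in $T$;
\item[(b)] $Z_T(F)\to Z_\infty(F)$ as $T\to\infty$;
\item[(c)] $Z_T(F)=Z_\infty(F)$ if $\hat F$ is supported in $[-\delta,\delta]$,
for a fixed small $\delta$.
\end{enumerate}
By (a), (c) and \eqref{split}, the function $(Z_T-Z_\infty)(e^{-t\lambda^2})$ is
$O(t^\infty)$ as $t\to0$, uniformly in $T$. By (b) and dominated convergence, its
integral over $(0,1]$ against $dt/t$ tends to zero. The kernels have constant
dimension, so the part $t'\le1$ of \eqref{G} converges.

By Proposition \ref{gap}(2), the part $t'\geq1$ is given by $Z_T(F)$ for a single
even Schwartz function $F$. Namely, $F$ vanishes near $0$ and equals
$\int_1^\infty e^{-t\lambda^2}dt/t$ for $|\lambda|\ge c_0$. This part converges
by (b).
\end{proof}

\section{Renormalized analytic torsion of the model cusp}\label{sec-model}

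Let $P=\mathbb P(L\oplus\cO)$ be the compactification of $L$ by the section
$\{u=-\infty\}$, with the bundle $\pi^*\cV$. We use two profiles on $\R_u$:
\begin{itemize}
\item $\pr^0$ has $a=w_m=1$ and $b=(2\cosh\frac u2)^{-2}$, and gives smooth
metrics on $P$;
\item $\pr^1$ equals $\pr^0$ for $u\le1$, and is the cusp profile for $u\ge2$.
\end{itemize}
With $\pr^1$, Assumption \ref{A} holds with one cusp. A quantity is called
\emph{universal} if it depends only on $n$, $V$ and the profiles, and not on
$(A,L)$.

\begin{Prop}\label{model}
There are universal constants $c,e$ such that the Quillen metrics of $\pr^1$ and
$\pr^0$ satisfy
\[
\log\frac{\|\cdot\|^2_{Q,1}}{\|\cdot\|^2_{Q,0}}=c\,\sd+e+\frac{\rk V}2\,\sk(A,L).
\]
\end{Prop}

\begin{proof}
\emph{Step 1: the universal modes.}
We decompose both complexes as in \eqref{modes}. For $j\ne0$, the Stone--von
Neumann theorem writes $L^2(A,L^{-j})$ as a sum of $|j|^g\sd$ copies of a fixed
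space, on which the covariant derivatives act by fixed creation and annihilation
operators. So the modes $j\ne0$ together form $\sd$ copies of a universal
complex.

The mode $j=0$ splits further along the characters of $A$. These are indexed by
a lattice of constant $(0,1)$-forms $\xi$, where $|\xi|^2$ runs through the
spectrum of the scalar $\db$-Laplacian of $A$. On the summand $\mathcal C_\xi$,
the operator $\db_A$ acts on $\bigwedge\C^g\otimes V$ as $\xi\wedge+\vartheta$.
The complex $\mathcal C_\xi$ is defined for every $\xi\in\C^g$. By
$U(g)$-invariance it depends only on $\mu=|\xi|^2$, up to unitary equivalence.

For $\xi\ne0$, the anticommutator of the differential with contraction by
$\xi/|\xi|^2$ is the identity plus a bounded nilpotent operator. So
$\mathcal C_\xi$ is acyclic. In orthonormal frames
$\eth_\xi=\eth_0+a^{-1/2}c(\xi)$, where $c(\xi)$ is Clifford multiplication. The
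anticommutator of the two summands has order zero and is $O(|\xi|a^{-1/2})$.
Hence
\begin{equation}\label{lower}
\eth_\xi^2\ge\eth_0^2+\frac{\mu}{2a}-C .
\end{equation}
At the cusp $1/a$ grows exponentially with arc length. So $\eth_\xi$ has discrete
spectrum, and $\Tr(1+\eth_\xi^2)^{-l}=O(\mu^{-l/2})$ for large $l$ and $\mu$
bounded away from zero.

The same contraction on $A$ shows that $H^*(P,\pi^*\cV)=H^*(A,\cV)$ is spanned by
constant forms. So all cohomology lies in $\mathcal C_0$. This complex is
universal, apart from a factor $\sd$ in its norm. Hence the ratio of the two
$L^2$ metrics on $\lambda$ is universal.

For either profile, the function $G$ of \eqref{G} is therefore
\begin{equation}\label{three}
G=\sd\,G'+G''+G_\Lambda,\qquad
G_\Lambda(t)=\sum_{\xi\ne0}\int_t^\infty\Theta(t',|\xi|^2)\frac{dt'}{t'},
\end{equation}
where $\Theta(t,\mu)=\Str(\sN e^{-t\eth_\xi^2})$ and $G',G''$ are universal. We
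show below that $G_\Lambda$ has an asymptotic expansion. Since $\sd$ takes more
than one value, $G'$ and $G''$ are linear combinations of functions
$G-G_\Lambda$, and so have regularized limits too. The same remark justifies
taking $\LIM_{Y\to\infty}$ term by term in \eqref{three}. It remains to study
$G_\Lambda$.

\emph{Step 2: scaling.}
Let $\sB$ act on $\bigwedge^q\C^g\otimes V_m$ as $\beta=q+m-n$. The complex
$\mathcal C_\xi$ is the de Rham complex of the line, with the metric $b\,du^2$
and coefficients in $(\bigwedge\C^g\otimes V,\,\xi\wedge+\vartheta)$. The
coefficients carry the metric $\rho_{q,m}b^{1/2}$, which is $u^{\sB}$ at the
cusp.

The operator $\vartheta$ commutes with $\sB$, while $\xi\wedge$ raises $\sB$ by
one. So replacing $\xi$ by $e^\sigma\xi$ is equivalent to multiplying the
coefficient metric by $e^{2\sigma\sB}$. For $\pr^1$ we also pull back by a
diffeomorphism of the line which is the identity for $u\le1$ and is
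$u\mapsto e^{-2\sigma}u$ for $u\ge3$. This undoes the change of metric on
$\{u\geq3\}$.

The first formula in \eqref{var} now gives
\[
\mu\partial_\mu\Theta=t\partial_t\Xi,\qquad\Xi(t,\mu):=\Str(We^{-t\eth_\xi^2}).
\]
For $\pr^0$ we have $W=\sB$. For $\pr^1$, $W$ is a universal bundle endomorphism
which equals $\sB$ for $u\le1$ and \emph{vanishes for $u\ge3$}. Integrate first
in $t$, using acyclicity, and then in $\mu$, using \eqref{lower}. This yields
\begin{equation}\label{GL}
G_\Lambda(t)=\sum_{\xi\ne0}\int_{|\xi|^2}^\infty\Xi(t,\mu)\frac{d\mu}\mu .
\end{equation}

\emph{Step 3: expansion of $\Xi$.}
In this step, an expansion $\sum t^l\phi_l(t\mu)$ has universal Schwartz
coefficients $\phi_l$ on $[0,\infty)$. For every $l'$, the remainder after
sufficiently many terms is $O(t^{l'}(1+t\mu)^{-l'})$, for $t\le1$ and $\mu$
bounded away from zero.

For $\pr^0$, the complex $\mathcal C_\xi$ is the tensor product of the
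finite-dimensional complex $(\bigwedge\C^g\otimes V,\,\xi\wedge+\vartheta)$ and
the circle-invariant Dolbeault complex of the round sphere. The latter has index
one. So
\[
\Xi^0(t,\mu)=\Str\Bigl(\sB\exp\bigl(-(c(\sqrt t\,\xi)+\sqrt t\,(\vartheta+\vartheta^*))^2\bigr)\Bigr).
\]
This is a smooth function of $(\sqrt t\,\xi,\sqrt t)$. It is radial in the first
variable, and unchanged if both variables change sign. Taylor's formula gives
\begin{equation}\label{Xi0}
\Xi^0\sim\sum_{l\ge0}t^l\psi_l(t\mu),\qquad\psi_0(x)=\Str(\sB)\,e^{-x}.
\end{equation}
Here $\Str\sB=-\rk V$ if $g=1$, and $\Str\sB=0$ if $g\ge2$.

For $\pr^1$, choose a function $\chi_0(u)$ with $\chi_0=1$ for $u\le-\frac12$ and
$\chi_0(u)+\chi_0(-u)=1$. Write $W=\chi_0\sB+W'$, where $W'$ is supported in
$[-\frac12,3]$. The propagation speed of $\eth_\xi$ is independent of $\xi$. By
\eqref{split} and the trace bound after \eqref{lower}, we may therefore alter the
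profile away from the support of either summand, with an error
$O(t^\infty\mu^{-\infty})$.

In particular, the contribution of $\chi_0\sB$ can be computed with $\pr^0$. The
reflection $u\mapsto-u$ is a symmetry of that complex, so this contribution is
$\frac12\Xi^0$.

Near the support of $W'$, the operator $\eth_\xi$ is the Fourier transform in $y$
of a Dirac type operator on $\R\times\C^g$. Apply the symbolic construction of
the heat kernel \cite[\S1.8]{Gil}, omitting the integration over $\xi$. It
expands the contribution of $W'$ in terms $t^{(l-1)/2}f_l(\sqrt t\,\xi)$, where
$f_l$ is a Schwartz function of parity $(-1)^l$. The contribution is radial in
$\xi$, so $f_l=0$ for odd $l$. Altogether
\begin{equation}\label{Xi1}
\Xi^1-\tfrac12\Xi^0\sim\sum_{l\ge0}t^{l-1/2}\phi_l(t\mu).
\end{equation}

\emph{Step 4: summation over the lattice.}
Insert \eqref{Xi0} and \eqref{Xi1} into \eqref{GL}, and apply Lemma
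\ref{lattice} to each term. The remainders contribute $o(1)$. The half-integer
powers in \eqref{Xi1} produce no constant term. Among the terms of \eqref{Xi0},
the one with $l=g$ contributes a universal multiple of $\sd$. The one with $l=0$
contributes $\Str(\sB)\zeta_A'(0)$ plus a universal constant, and the others
contribute nothing.

By \eqref{G} and \eqref{three}, the two torsions thus differ by
\[
\theta^1-\theta^0=c\,\sd+e'+\tfrac12\Str(\sB)\,\zeta'_A(0),
\]
with universal $c,e'$. For $g\ge2$ the last term vanishes. For $g=1$, Kronecker's
limit formula \cite{RS} says that $-\zeta_A'(0)$ equals $\sk(A,L)$ plus an
absolute constant.
\end{proof}

\section{Relating the Quillen metrics of $X$ and $\oX$}\label{sec-proofs}

Over small open subsets of $A$, the data $(L,\cV)$ are isomorphic to the standard
ones on $\C^g$. So a locally defined density built from profiles is a universal
function of $u$ times $\omega_A^g\wedge du\wedge ds$. We will use the following
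consequence repeatedly:
\begin{equation}\label{loc}
\text{\emph{the integral of such a density is a universal multiple of $\sd$.}}
\end{equation}

\subsection*{Proof of Theorems \ref{main1} and \ref{main2}}

Let $\varepsilon=1$. By Theorem \ref{glue} we may replace $X$ by the disjoint
union of the models $P_i$ with the profile $\pr^1$. (For caps of small height we
first pass to a higher cap, using \eqref{var} and \eqref{loc}.) On $P_i$, the
capped profile and $\pr^0$ both define smooth metrics. By \eqref{var} and
\eqref{loc}, the logarithms of their Quillen metrics differ by a universal
multiple of $\sd_i$. So \eqref{comparison} follows from Proposition \ref{model}.

Let $\varepsilon=-1$, and put $E^\vee=K_X\otimes E^*$. This bundle has the
weights $n+1-m\le0$, and its canonical extension is $K_{\oX}\otimes\oE^*$. The
Hodge star intertwines $\Delta_q$ on $E$ with $\Delta_{n-q}$ on $E^\vee$,
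pointwise isometrically, and turns caps into caps. Smooth forms with values in
$\oE$ are square integrable, and their inclusion is compatible with Serre
duality. Hence Theorem \ref{main1} for $E$ follows from the case of $E^\vee$.

Serre duality identifies $\lambda(\oE)$ with the $(-1)^{n+1}$-th power of the
determinant line for $E^\vee$. This is an isometry, provided the torsion of
$E^\vee$ is formed with $\sN-n$ in place of $\sN$. That replacement has no effect
on compact manifolds. The proof of Theorem \ref{glue} works degree by degree. In
Proposition \ref{model} the function $\Theta$ does not change, because
$\mathcal C_\xi$ is acyclic, and the other terms remain universal. So
\eqref{comparison} holds with the coefficient $(-1)^{n+1}\frac12\rk V$ in front
of $\sk$. Since $\sk=0$ unless $n=2$, this is the claim. \qed

\subsection*{Proof of Theorem \ref{main3}}

Choose a K\"ahler cap $\pr$ at a large height $T$. By Theorem \ref{main2},
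$\adeg\,\lambda(\overline\cE)_Q$ equals the corresponding degree for $\pr$, minus
half the right-hand side of \eqref{comparison}. Theorem \ref{GSthm} computes the
degree for $\pr$. We rewrite its right-hand side, discarding universal multiples
of $\sum\sd_i$.

Choose smooth metrics on $T_{\log}$, $\Ec$ and $\cO(D)$ as follows. Outside
$\{u>T\}$ they are $\omega$, $h$ and the metric with $|s_D|=1$, where $s_D$ is
the canonical section. On the cusps they are given by fixed profiles, with
$a=b=w_m=1$ and $|s_D|^2=e^{-u}$ near $D$.

Let $\mathcal F$ be the fibre product of $\cT$ and $\cO(\cD)$ over
$\mathcal N=\cO(\cD)|_\cD$. It is locally free, and there are exact sequences
\[
0\to\cT_{\log}\to\mathcal F\to\cO(\cD)\to0,\qquad
0\to\cO\to\mathcal F\to\cT\to0 .
\]
Over $X$ we have $\mathcal F=TX\oplus\cO$. Give $\mathcal F$ the direct sum metric
outside the cusps, and inside them a fixed smooth metric invariant under the
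local symmetries. The Bott--Chern forms of the two sequences are then supported
in the cusps, and \eqref{loc} applies to them. The same holds for the isomorphism
$\overline\cE\cong\cE$ or $\overline\cE\cong\cE\otimes\cO(-\cD)$.

We have $1+x\,\mathsf b(x)=x/(1-e^{-x})$ for $\varepsilon=1$, and
$1+x\,\mathsf b(x)=e^{-x}x/(1-e^{-x})$ for $\varepsilon=-1$. So, with
$\hat x=\widehat c_1(\cO(\cD))$, we may replace
$\aTd(\cT)\,\ach(\overline\cE)$ by
\[
\aTd(\cT_{\log})\,\ach(\cE)\,\bigl(1+\hat x\,\mathsf b(\hat x)\bigr).
\]

For an arithmetic class $z$ with curvature form $\omega(z)$,
\[
\adeg(\hat x\,z)=\adeg_\cD(z|_\cD)-\int\log|s_D|\,\omega(z).
\]
In our case \eqref{loc} applies to the integral. It also applies to the
Bott--Chern form of $0\to\cO\to\cT_{\log}|_\cD\to\cT_\cD\to0$. Thus the summand
containing $\hat x$ gives the second line of Theorem \ref{main3}.

In the summand $\aTd(\cT_{\log})\,\ach(\cE)$ we pass from the smooth metrics to
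the automorphic ones. By \cite{BKK}, this changes the arithmetic degree by the
convergent integral of a Bott--Chern form. That form is built locally from the
two sets of metrics and vanishes where they agree, so \eqref{loc} applies again.

Finally, the $R$-terms for $(T\oX,\oE)$ and for $(T_{\log},\Ec)$ differ by a
characteristic number of $D$. The bundles $T_{\log}|_D$ and $\Ec|_D$ have trivial
rational Chern classes. So this number is a universal multiple of
$\int_Dc_1(\mathcal N)^g$, and hence of $\sum\sd_i$.

This proves the formula with a constant $C(V,T)$, for all large $T$. We can
choose the profiles to depend smoothly on $T$, and then $C(V,T)$ is continuous in
$T$. No other term involves $T$, so $C(V,T)\sum\sd_i$ is constant modulo a
countable group. Hence $C(V,T)$ is constant for large $T$, and we call this value
$C(V)$. \qed

\appendix

\section{An auxiliary result on relative traces}

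The following is a variant of standard results on relative traces, cf.\
\cite{Mue}.

\begin{Lem}\label{rel}
Let $Z,Z'$ be complete, possibly compact, Hermitian manifolds of dimension $n$
with Hermitian holomorphic bundles, identified over an open set. Let $\chi$ be a
smooth real function whose support lies in this set and is closed in both
manifolds, and suppose that $d\chi$ has compact support. Let $F$ be an even
Schwartz function.
\begin{enumerate}
\item The integral
\[
I(F)=\int\chi^2\bigl(\tr_qF(\eth')-\tr_qF(\eth)\bigr)
\]
converges along any compact exhaustion. It is bounded by a Schwartz seminorm of
$F$, with a constant depending only on $\chi$ and the geometry near
$\operatorname{supp}d\chi$.
\item Suppose that the metrics depend on $T$, agree with those for $T=\infty$ on
any given compact set once $T$ is large, and that $\eth_T\to\eth_\infty$ and
$\eth'_T\to\eth'_\infty$ in the strong resolvent sense. Then
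$I_T(F)\to I_\infty(F)$.
\end{enumerate}
The same bound and convergence hold for $\int\phi\,\tr_qF(\eth)$ if
$\phi\in C_c^\infty(Z)$.
\end{Lem}

\begin{proof}
Put $[F]:=F(\eth')\chi-\chi F(\eth)$. The integrand of $I(F)$ is the pointwise
trace of $\chi[F]$ in degree $q$. The operator $B=\eth'\chi-\chi\eth$ is a
compactly supported bundle map, and Duhamel's formula gives
\[
[F]=\frac i{2\pi}\int\hat F(s)\int_0^se^{i(s-s')\eth'}B\,e^{is'\eth}\,ds'\,ds .
\]
Write $F=F_1F_2$ with $F_2=(1+\lambda^2)^{-n-1}$. Then
$[F]=F_1(\eth')[F_2]+[F_1]F_2(\eth)$. So $\chi[F]$ is an absolutely convergent
integral of products of bounded operators, each containing a factor
$BF_2(\eth)$ or $F_1(\eth')B$.

By interior elliptic estimates, $BF_2(\eth)$ and the adjoint of $F_1(\eth')B$ map
$L^2$ boundedly into the space of $H^{2n+2}$ sections supported in
$\operatorname{supp}d\chi$. The embedding $\iota$ of this space into $L^2$ is
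trace class. This proves (1).

For (2), permute the factors cyclically. The trace of each product, or its
complex conjugate, becomes $\Tr(\iota S_T)$, where the $S_T$ are uniformly
bounded and converge weakly. Such traces converge, and (2) follows by dominated
convergence. The last statement follows by applying the same argument to
$\phi F(\eth)$.
\end{proof}

\section{An auxiliary result on lattice sums}

Let $\zeta_A(s)=\sum_{\xi\ne0}|\xi|^{-2s}$ be the zeta function of the scalar
$\db$-Laplacian of $(A,\omega_A)$.

\begin{Lem}\label{lattice}
For a Schwartz function $\phi$ on $[0,\infty)$ there are constants
$c_\phi,c'_\phi$, independent of $(A,L)$, such that as $t\to0$
\[
\sum_{\xi\ne0}\int_{|\xi|^2}^\infty\phi(t\mu)\frac{d\mu}\mu
=c_\phi\,\sd\,t^{-g}+\phi(0)\bigl(\zeta'_A(0)+\log t\bigr)+c'_\phi+O(t^{3/4}).
\]
\end{Lem}

\begin{proof}
Let $\tilde\phi(s)=\int_0^\infty\phi(x)x^{s-1}dx$. This function has at most
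simple poles, located at $0,-1,-2,\dots$, with residue $\phi(0)$ at $0$. It
decays rapidly on vertical lines. The sum equals
\[
\frac1{2\pi i}\int_{\operatorname{Re}s=g+1}\frac{\tilde\phi(s)}s\,\zeta_A(s)\,t^{-s}\,ds .
\]
The Epstein zeta function $\zeta_A$ grows polynomially in vertical strips and
satisfies $\zeta_A(0)=-1$. Its only pole is at $s=g$. This pole is simple, and
its residue is a fixed multiple of the volume $\sd$. Shifting the contour to
$\operatorname{Re}s=-\frac34$ proves the claim.
\end{proof}

\end{document}
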